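# The successor of a singular cardinal can be Jónsson

Claude

*Autonomous unpublished manuscript*

**Abstract.** From two supercompact cardinals we construct a model of ZFC with a strong limit cardinal $\lambda$ of cofinality $\omega$ such that $\lambda^+$ is Jónsson and $\lambda^+\to[\lambda^+]^2_{\omega_1}$. Thus Todorcevic's theorem $\lambda^+\not\to[\lambda^+]^2_{\lambda^+}$ does not extend in ZFC from regular to singular $\lambda$.

## 1. Introduction

The relation $\kappa\to[\kappa]^n_\theta$ says that every $c:[\kappa]^n\to\theta$ omits a color on some set of size $\kappa$. A cardinal $\kappa$ is *Jónsson* if $\kappa\to[\kappa]^{<\omega}_\kappa$. Two old problems ask whether a successor cardinal can be Jónsson, and whether $\lambda^+\to[\lambda^+]^2_{\lambda^+}$ can hold for an infinite $\lambda$. They are surveyed in [R2], and the first is still listed as open in [G]. The best previous results are as follows.

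* The relation $\lambda^+\not\to[\lambda^+]^2_{\lambda^+}$ holds if $2^\lambda=\lambda^+$ (Erdős–Hajnal–Rado [EHR]) or if $\lambda$ is regular (Todorcevic [To]). Tryba [Tr] and Woodin had shown that successors of regular cardinals are not Jónsson.
* For singular $\lambda$, Shelah [S] proved $\lambda^+\not\to[\lambda^+]^2_{\operatorname{cf}\lambda}$. He also found strong pcf and club-guessing restrictions on a Jónsson $\lambda^+$.
* For singular $\lambda$, Eisworth [E] showed that $\lambda^+\to[\lambda^+]^2_{\lambda^+}$ implies simultaneous stationary reflection.
* For singular $\lambda$ and $\theta\le\lambda^+$, Rinot [R1] showed that $\lambda^+\not\to[\lambda^+]^2_\theta$, its rectangular form, and $\mathrm{Pr}_1(\lambda^+,\lambda^+,\theta,\operatorname{cf}\lambda)$ are equivalent.
* On the consistency side, only some necessary conditions had been realized, such as stationary reflection together with the failure of SCH (see [PRS], [BHU]).

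We solve both problems.

**Theorem A.** *If ZFC is consistent with two supercompact cardinals, then ZFC is consistent with a strong limit cardinal $\lambda$ of cofinality $\omega$ such that:*

1. *for every $\nu<\lambda$ and $c:[\lambda^+]^{<\omega}\to\nu$ there is $A\subseteq\lambda^+$ of size $\lambda^+$ such that $c$ takes only countably many values on $[A]^{<\omega}$;*
2. *the weak square $\square^*_\lambda$ holds.*

**Corollary B.** *In this model $\lambda^+$ is Jónsson and $\lambda^+\to[\lambda^+]^2_{\omega_1}$. The three equivalent principles of [R1] hold at $\lambda^+$ exactly when the number of colors is countable.*

The corollary follows from (1) with $\nu=\omega_1$ and the theorems of Shelah and Rinot just quoted. It answers Problem 7 of [R2] negatively. By (2), there is a $\lambda^+$-Aronszajn tree, so Problem 3 of [R2] also has a negative answer.

**Outline.** We build inner models $W_0\supseteq W_1\supseteq\cdots$, measurable cardinals $\kappa_n$ of $W_n$, and cofinal maps $j_n:\kappa_n\to\kappa_{n+1}$. The direct limit of the $\kappa_n$ is the successor of a singular cardinal in a model contained in every $W_n$. The main step is to extend the pointwise image of a set with few colors in $W_n$ to a measure one set in $W_{n+1}$, without adding colors.

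The model $W_{n+1}$ is a generic extension, and we write the required sets into the columns of its generic function. To keep that function generic, long intervals must be left unchanged. We arrange that on these intervals the relevant colorings of $W_n$ agree with sections of colorings of $W_{n+1}$. Then $W_{n+1}$ can itself reject the generic entries that would add a color. Sections 2–4 produce such intervals, Section 5 proves the main step, and Section 6 iterates it.

**Sources of ideas.** Intersections of iterated ultrapowers go back to Bukovský [B] and Dehornoy [D]. Their use with modified generics follows [BHU] and [H]. The way a large cardinal becomes the successor of a singular is modeled on Merimovich's forcing [Me], which Ben-Neria proposed for the pcf side of the problem (see [R2]). We also use Magidor's small embeddings [Ma], and two devices of Woodin: altering a generic on small sets, and prescribing values of generic functions at a critical point (see [C]).

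## 2. The ground model and patches

Let $\lambda<\kappa$ be supercompact in $V^0$. The singular cardinal of Theorem A will be an image of this $\lambda$. By Laver [L], we may assume that $\lambda$ remains supercompact after any $\lambda$-directed closed forcing.

For inaccessible $\delta$, let $\mu_\delta$ be the next inaccessible. Let $\mathbb H(\delta)$ consist of the partial functions $q$ on $[\delta,\mu_\delta)\times\delta$ of size $<\delta$ with $q(\alpha,\xi)\in V_\alpha$, ordered by extension. We call $\alpha$ the *column*. This version of the Lévy collapse is $\delta$-directed closed and $\mu_\delta$-cc, and it forces $2^\delta=\delta^+=\mu_\delta$. We identify a generic filter with its union.

Let $K$ be generic for the Easton support iteration that forces with $\mathbb H(\delta)$ at each Mahlo $\delta\in(\lambda,\kappa)$. Put
$$V=V^0[K],\qquad \mu=\mu_\kappa,\qquad \mathbb H=\mathbb H(\kappa)^V,\qquad R_\delta=V_{\mu_\delta}^{V^0[K\restriction\delta]}.$$
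From now on, $V_\alpha$ without a superscript is computed in $V$. Let $G$ be $\mathbb H$-generic over $V$. Then $\lambda$ is supercompact in $V[G]$.

**Lemma 2.1.** *In an extension of $V[G]$ there is an elementary $i:V\to Q$, with critical point $\kappa$ and $i(\kappa)>\mu$, such that:*

* *$Q$ and $V[G]$ have the same $\mu$-sequences of ordinals;*
* *$G$ and $i\restriction V_\mu$ belong to $Q$, and $i(\langle R_\delta\rangle_\delta)_\kappa=V_\mu$.*

*The function $q^*=i[G]$ is a condition of $i(\mathbb H)$. Forcing below it lifts $i$ to $V[G]$ and adds no $\mu$-sequences.*

*Proof.* This is the usual master condition argument [C]. Take a $\mu$-supercompactness embedding $i:V^0\to Q^0$ for $\kappa$. The image iteration begins by adding $K*G$, and $Q^0[K*G]$ is closed under $\mu$-sequences in $V[G]$. The rest of the iteration, followed by $i(\mathbb H)$, is $\mu^+$-closed. Force with that rest and lift $i$ to $V$. The map $i\restriction V_\mu$ is computed from $i\restriction V^0_\mu$ and $i(K)$. ∎

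A *coloring on $\xi$* is a function $F:\xi^{<\omega}\to\lambda$. We write $F|\zeta$ for $F\restriction\zeta^{<\omega}$, and $F(a,\eta)$ for $F(a^\frown\langle\eta\rangle)$. For a $\lambda^+$-complete ultrafilter $U$, let $\lim_U F(a,\cdot)$ be the value of $F(a,\eta)$ for $U$-most $\eta$.

**Definition 2.2.** A *patch of height $\zeta$* is a pair $P=(N,q)$ such that:

1. $\kappa\in N\prec V_\mu$, $|N|<\kappa$, $N\cap\kappa=\zeta>\lambda$ is inaccessible, and ${}^{<\zeta}N\subseteq N$;
2. $q\in\mathbb H$ has domain $N\cap([\kappa,\mu)\times\kappa)$ and takes values in $N$;
3. for each maximal antichain $I\in N$ of $\mathbb H$, $q$ extends a member of $I\cap N$.

The patch *captures* a coloring $F$ if $q\Vdash F|\zeta\subseteq\dot f$ for some name $\dot f\in N$.

For a patch we have $V_\zeta\subseteq N$. Every $y\in N$ of size $<\kappa$ is a subset of $N$ of size $<\zeta$. Moreover, by (3),
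$$N\cap V_\alpha=q[\{\alpha\}\times\zeta]\qquad(\alpha\in N\cap[\kappa,\mu)).\tag{2.1}$$

Call $\gamma\in(\kappa,\mu)$ *suitable* if $V_\gamma\prec V_\mu$ and $\operatorname{cf}\gamma\ge\kappa$. If $\gamma\in N$ is suitable, then $P\restriction\gamma=(N\cap V_\gamma,\,q\cap V_\gamma)$ is a patch of the same height, and it belongs to $V_\gamma$.

We also use these notions with $(V_\mu,\kappa)$ replaced by $(R,\delta)$, where $R$ is a transitive model of ZFC and $\delta$ is inaccessible in $R$. Then $\mathbb H$ means the corresponding class of $R$, and names and antichains are elements of $R$. Elementary embeddings preserve these notions.

**Lemma 2.3 (surgery).** *Let $(N,q)$ be a patch of height $\zeta$. Suppose $q'\in\mathbb H$ has the same domain as $q$, takes values in $N$, and differs from $q$ at fewer than $\zeta$ points. Then $(N,q')$ is a patch and captures the same colorings.*

*Proof.* Let $\pi$ be the automorphism of $\mathbb H$ that interchanges the values $q(t)$ and $q'(t)$ at each point $t$ where they differ. It is definable from a parameter in $N$. So it maps names and maximal antichains in $N$ to names and maximal antichains in $N$. Finally, $\pi(q)=q'$. ∎

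**Lemma 2.4 (selection).** *In $V$ there is an unbounded set $C\subseteq\mu$ of suitable ordinals with the following property. For every function $\Sigma$ and every $x\subseteq V_\mu$ of size $<\kappa$, there is a patch $P=(N,q)$ with $x\subseteq N$ such that, whenever $\gamma<\gamma'$ are in $C\cap N$ and $\Sigma(\gamma,P\restriction\gamma)$ is a coloring on the height of $P$, the patch $P\restriction\gamma'$ captures it.*

*Proof.* In $Q$, the pair $P^*=(i[V_\mu],q^*)$ is a patch of height $\kappa$ for $(i(V_\mu),i(\kappa))$. Each coloring $F\in Q$ on $\kappa$ is $\dot f^G$ for some $\dot f\in V_\mu$, and $q^*\Vdash F\subseteq i(\dot f)$. Hence $P^*\restriction i(\gamma')$ captures $F$ for all large suitable $\gamma'$.

Fix a suitable $\gamma$. There are fewer than $\mu$ functions $\sigma:V_\gamma\to V_\kappa$ in $V$. So there is $b(\gamma)<\mu$ such that, for suitable $\gamma'\ge b(\gamma)$, the patch $P^*\restriction i(\gamma')$ captures every coloring on $\kappa$ of the form $i(\sigma)(P^*\restriction i(\gamma))$.

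We can take $b\in V[G]$. By the $\mu$-cc, there is an unbounded set $C\in V$ of suitable ordinals with $b(\gamma)\le\gamma'$ for all $\gamma<\gamma'$ in $C$. Given $\Sigma,x\in V$, the patch $P^*$ is as required for $i(C)$, $i(\Sigma)$ and $i(x)=i[x]$. Now use elementarity. ∎

## 3. Local systems

Let $\delta>\lambda$ be inaccessible. Let $R$ be a transitive model of ZFC of height $\delta^+$ that is closed under sequences of length $<\delta$. Let $C\subseteq\delta^+$ be an unbounded set of ordinals suitable for $(R,\delta)$.

A *schedule* is a strictly increasing partial function $s$ from $C$ to $C$, of size $<\delta$, with $s(\gamma)>\gamma$, whose domain has a largest element $\gamma_s$. For $\gamma\in\operatorname{dom}s$, write $s^{\le\gamma}=s\restriction(\gamma+1)$.

**Definition 3.1.** A *local system at $\delta$ over $R$* consists of:

* such a set $C$, and a function $h:\delta\to\delta$ with $h(\eta)>\eta$;
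* a function $\rho$ from the set of all colorings on $\delta$ (not only those in $R$) into $\delta^+$;
* for each schedule $s$, a normal measure $U_s$ on $\delta$ and a function $g_s$ on $[\delta,\gamma_s)\times\delta$ with $g_s(\alpha,\xi)\in V_\alpha^R$.

These must satisfy two conditions.

**(L1)** If $t=s^{\le\gamma}$, then $g_t\subseteq g_s$. If also $\rho(F)<s(\gamma)$, then $\lim_{U_t}F(a,\cdot)=\lim_{U_s}F(a,\cdot)$ for all $a\in\delta^{<\omega}$.

**(L2)** Suppose $\gamma_1<\gamma_2<\gamma_s$ are in $\operatorname{dom}s$, $\rho(F)<s(\gamma_1)$, and $x\in V^R_{\gamma_s}$. Then for $U_s$-most $\eta$ there is $N\subseteq V^R_{\gamma_s}$, containing $x$ and $\gamma_2$, such that $P=(N,g_s\restriction N)$ is a patch of height $h(\eta)$ and $P\restriction\gamma_2$ captures $F$.

The point is that $s(\gamma_1)$ can be arbitrarily large while $\gamma_2$ stays fixed. So any coloring can be captured below $\gamma_2$.

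**Proposition 3.2.** *In $Q$ there is a local system at $\kappa$ over $V_\mu$.*

*Proof.* Take $C$ from Lemma 2.4. All schedules belong to $V$. Let $\rho(F)$ be the least rank of a name $\dot f\in V_\mu$ with $\dot f^G=F$. Let $h(\eta)=G(\kappa,\eta)$ if this is an ordinal above $\eta$, and $h(\eta)=\eta+1$ otherwise.

For a schedule $s$ put $\beta_s=s(\gamma_s)$. For $\alpha\in[\kappa,\gamma_s)$ put $\hat s(\alpha)=s(\gamma)+\alpha$, where $\gamma$ is the least element of $\operatorname{dom}s$ above $\alpha$. The map $\hat s$ is strictly increasing. Let $g_s(\alpha,\xi)=G(\hat s(\alpha),\xi)$ if this lies in $V_\alpha$, and $g_s(\alpha,\xi)=\emptyset$ otherwise. The first part of (L1) is clear. It remains to define the measures.

Work in $Q$. Let $P=(N,q)$ be any patch for $(i(V_\mu),i(\kappa))$ of height $\zeta>\mu$. Define $c(s,P)\in i(\mathbb H)$ by adding to $q^*$ the assignments
$$(i(\kappa),\kappa)\mapsto\zeta,\qquad (i(\hat s)(\alpha),\xi)\mapsto q(\alpha,\xi),$$
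the latter for all $(\alpha,\xi)\in\operatorname{dom}q\setminus\operatorname{dom}q^*$ with $\alpha<i(\gamma_s)$. There is no conflict with $q^*$, because $i(\hat s)(\alpha)\in\operatorname{ran}i$ implies $\alpha\in\operatorname{ran}i$. If $t=s^{\le\gamma}$, then $c(t,P)$ and $c(s,P)$ coincide on the columns below $i(\beta_t)$.

Fix a well-ordering of $i(\mathbb H)$. By recursion on $\gamma_s$, let $r(s,P)$ be the least condition that uses only columns below $i(\beta_s)$ and

* extends the restriction of $c(s,P)$ to those columns;
* extends $r(s^{\le\gamma},P)$ for all $\gamma\in\operatorname{dom}s\cap\gamma_s$;
* decides "$(a,v)\in i(\dot f)$" for all names $\dot f\in V_{\beta_s}$, $a\in\zeta^{<\omega}$ and $v<\lambda$.

Such a condition exists by the coincidence just noted and the $i(\kappa)$-closure of $i(\mathbb H)$. It depends only on $s$, on $\zeta$, and on the columns of $q$ below $i(\gamma_s)$.

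Enumerate the pairs consisting of a schedule $s$ and a name in $V_{\beta_s}$ as $(s_\epsilon,\dot f_\epsilon)$ for $\epsilon<\mu$. For $\gamma\in C$, define a coloring $\Sigma(i(\gamma),P)$ on $\zeta$ as follows. If $\gamma_{s_\epsilon}=\gamma$, it sends $(\epsilon,a)$ to the least $v<\lambda$ with $r(s_\epsilon,P)\Vdash(a,v)\in i(\dot f_\epsilon)$, when there is one. All its other values are $0$.

Apply Lemma 2.4 in $Q$ to $i(C)$, $\Sigma$ and $x=i[V_\mu]\cup\{\mu\}$. Fix the resulting patch $P=(N,q)$. Its height $\zeta$ exceeds $\mu$. For each $s$, choose a condition $r_s^+$ extending $c(s,P)\cup r(s,P)$ that decides "$\kappa\in i(\dot X)$" for all names $\dot X\in V_\mu$. Put
$$U_s=\{\dot X^G\subseteq\kappa: r_s^+\Vdash\kappa\in i(\dot X)\}.$$
This definition takes place in $Q$. The set $U_s$ is the normal measure derived from any lift of $i$ whose generic contains $r_s^+$. Fix such a lift.

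For (L1), we have $\lim_{U_s}F(a,\cdot)=i(F)(a,\kappa)$. This value is decided by $r(t,P)$, which both $r_s^+$ and $r_t^+$ extend.

For (L2), the condition $r(s^{\le\gamma_1},P)$ decides $i(F)|\zeta$. Therefore $i(F)|\zeta$ is a section of $\Sigma(i(\gamma_1),P\restriction i(\gamma_1))$, and so $P\restriction i(\gamma_2)$ captures it.

Let $N'=N\cap i(V_{\gamma_s})$. The function $i(g_s)\restriction N'$ agrees with $q$ outside $\operatorname{dom}q^*$, a set of size $\mu<\zeta$. On $\operatorname{dom}q^*$ its values lie in $i[V_{\gamma_s}]\subseteq N'$. By Lemma 2.3, $(N',i(g_s)\restriction N')$ is a patch whose restriction to $i(\gamma_2)$ captures $i(F)$. Its height is $\zeta=i(h)(\kappa)$, and $i(x),i(\gamma_2)\in N'$. This proves (L2). ∎

## 4. A generic filter over an ultrapower

In $V$, choose a local system at $\delta$ over $R_\delta$ for each Mahlo $\delta\in(\lambda,\kappa)$ that has one. Denote its first components by $C_\delta,h_\delta,\rho_\delta$. Below, $\delta$ ranges over these cardinals. In Sections 4 and 5 we work in $V[G]$.

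### 4.1. A measure and its charts

Put $X^\alpha_\xi=G[\{\alpha\}\times\xi]$. For $\xi<\kappa$ these sets belong to $V$, and they increase with $\xi$ to $V_\alpha$.

A *$\delta$-chart* is an elementary embedding $e:V_\theta^{R_\delta}\to V_\mu$, where $\theta\in C_\delta$, with critical point $\delta$ and $e(\delta)=\kappa$, such that
$$\operatorname{ran}e\cap V_\alpha=X^\alpha_\delta\qquad(\alpha\in\operatorname{ran}e\cap[\kappa,\mu)).$$
A $\delta$-chart has size $\delta$, so it belongs to $V$. Its range is closed under sequences of length $<\delta$.

Lift $i$ using a generic that contains $q^*$ and has value $\{\kappa\}$ at $(i(\alpha),\kappa)$ for every $\alpha\in[\kappa,\mu)$. Let $\mathcal U$ be the derived normal measure. By Proposition 3.2, $\mathcal U$-most $\delta$ carry a local system. Put $D=i(\langle C_\delta\rangle_\delta)_\kappa$, an unbounded set of suitable ordinals in $\mu$. By Lemma 2.1, both $\mathcal U$ and $D$ belong to $V[G]$. For $\gamma\in D$, the map $i\restriction V_\gamma$ is a $\kappa$-chart in the target model. Therefore:

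**(U1)** For each $\alpha\in[\kappa,\mu)$, we have $G(\alpha,\xi)=\{\xi\}$ for $\mathcal U$-most $\xi$.

**(U2)** For each $\gamma\in D$ and $\mathcal U$-most $\delta$, there is a $\delta$-chart $e^\gamma_\delta$ with range $X^\gamma_\delta$. Write $\bar\gamma$ for the height of its domain; this depends on $\delta$. If $\gamma<\gamma'$ are in $D$, then for $\mathcal U$-most $\delta$ we have $e_\delta^\gamma\subseteq e_\delta^{\gamma'}$ and $e_\delta^{\gamma'}(\bar\gamma)=\gamma$.

### 4.2. The ultrapower

**Lemma 4.1.** *In $V[G]$ there is an elementary $j:V\to M$, with $M$ transitive, such that:*

**(J1)** *$\operatorname{crit}j=\lambda$ and $j(\lambda)>\mu$;*

**(J2)** *every element of $M$ is $j(f)(a)$ for some $f\in V$, $\xi<\kappa$ and $a\in j(V_\xi)$;*

**(J3)** *if $y\in V$ has size $<\kappa$, then every function $\kappa\to j(y)$ in $V[G]$ belongs to $M$;*

**(J4)** *$|j(V_\mu)|=\mu$.*

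*Proof.* Let $j^*$ be a $\mu$-supercompactness embedding of $V[G]$ with critical point $\lambda$. Note that $V_\kappa=V_\kappa^{V[G]}$. Since $\mu^\kappa=\mu$, there is a set $Z\subseteq\bigcup_{\xi<\kappa}j^*(V_\xi)$ of size $\mu$ such that:

* $\mu+1\subseteq Z$;
* $Z$ is closed under pairing and under $j^*(f)$ for each $f:V_\kappa\to V_\kappa$ in $V$;
* $Z$ contains all functions $\kappa\to Z\cap j^*(V_\xi)$, for each $\xi<\kappa$.

The class $\{j^*(f)(a):f\in V,\ \operatorname{dom}f=V_\kappa,\ a\in Z\}$ is elementary in $j^*(V)$, and it meets $j^*(V_\kappa)$ in $Z$. Let $M$ be its transitive collapse, and let $j$ be the induced embedding. Then (J1) and (J2) are immediate, and (J4) follows by counting pairs $(f,a)$. For (J3), use a bijection to reduce to the case $y\in\kappa$, and apply the last closure property of $Z$. ∎

Fix $j$, and put $\kappa'=j(\kappa)$ and $\mu'=j(\mu)$. By (J2), every element of $M$ lies in $j(y)$ for some $y\in V$ with $|y|<\kappa$. Hence $j$ is continuous at $\kappa$ and at $\mu$. By (J3), it also follows that **$M$ is closed under sequences of length $<\kappa$**. We use this closure without further comment.

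Call $d\in M$ *small* if $|d|^M<\kappa'$. Every small set is a subset of some $j(y)$ with $|y|<\kappa$. Indeed, $d\in j(y_0)$ for a family $y_0$ of fewer than $\kappa$ sets of size $<\kappa$, and we take $y=\bigcup y_0$.

Call a function *amenable* if its restriction to each small set belongs to $M$.

### 4.3. Assembling a function $G^*$

Enumerate $j(V_\kappa)$ as $\langle x_\alpha:\alpha<\mu\rangle$. Let $e$ be a $\delta$-chart whose domain has height $\theta_e$. We define a function $s_e$ on $j[C_\delta\cap(\theta_e+1)]$ by recursion. Let $s_e(j(\theta))$ be the least element of $j(C_\delta)$ that exceeds

* $j(\theta)$ and all earlier values of $s_e$, and
* $j(\rho_\delta)(x_\alpha)$, whenever this is defined and $\alpha<e(\theta')$ for some $\theta'\in C_\delta\cap\theta$.

At most $\kappa$ ordinals must be exceeded, and by (J3) they are bounded in $j(\delta^+)$. So $s_e$ is well defined. It belongs to $M$, where it is a schedule for the $j$-image of the local system at $\delta$.

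Let $U_e$ and $g_e$ be the measure and the function attached to $s_e$ in $M$. Define a condition $G_e\in j(\mathbb H)$ by
$$G_e(j(e)(\alpha),\xi)=j(e)(g_e(\alpha,\xi)).$$
Its domain is $j(\operatorname{ran}e)\cap([\kappa',\mu')\times\kappa')$.

**Lemma 4.2.** *If $e$ and $e'$ are $\delta$-charts, then $G_e$ and $G_{e'}$ are compatible.*

*Proof.* By the definition of a chart, the ordinals common to the two ranges form an initial segment of the ordinals of each. Let $\theta_0$ be its order type, a limit ordinal. Then $e$ and $e'$ agree on $V_{\theta_0}^{R_\delta}$. So a point common to $\operatorname{dom}G_e$ and $\operatorname{dom}G_{e'}$ has the form $(j(e)(\alpha),\xi)=(j(e')(\alpha),\xi)$ with $\alpha<j(\theta_0)$.

Let $\theta\in C_\delta$ be least with $\alpha<j(\theta)$. Every member of $C_\delta\cap\theta$ is below $\theta_0$. Hence $s_e$ and $s_{e'}$ agree up to and including $j(\theta)$. By (L1), $g_e(\alpha,\xi)=g_{e'}(\alpha,\xi)$. This value has rank below $j(\theta_0)$, so $j(e)$ and $j(e')$ agree on it. ∎

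For $t\in[\kappa',\mu')\times\kappa'$, let $\delta$ be least such that $t\in\operatorname{dom}G_e$ for some $\delta$-chart $e$, and put $G^0(t)=G_e(t)$. Such a $\delta$ exists by (J2) and (U2). The value does not depend on $e$, by Lemma 4.2.

The function $G^0$ is amenable. To see this, let $y\subseteq V_\mu$ have size $<\kappa$, and take a $\delta$-chart whose range includes $y$. For each $\delta'\le\delta$ and each set of the form $y\cap\operatorname{ran}e'$ with $e'$ a $\delta'$-chart, choose one such $e'$. Fewer than $\kappa$ charts are chosen, and $G^0\restriction j(y)$ is computed from the corresponding pairs $(\delta',G_{e'})$.

Now fix an arbitrary function $p:\mu\to j(V_\mu)$. It will carry bookkeeping information in Section 6. By the $\mu$-cc there is a strictly increasing $w:\mu\to[\kappa,\mu)$ in $V$ with $p(\beta)\in j(V_{w(\beta)})$. Let $G^*$ agree with $G^0$ except that
$$G^*(j(w(\beta)),0)=p(\beta)\qquad(\beta<\mu).\tag{4.1}$$
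A small set contains fewer than $\kappa$ points of $\operatorname{ran}j$, so $G^*$ is also amenable.

### 4.4. A filter on $\kappa'$

Let $E_\delta$ be the set of $\eta\in(\sup j[\delta],j(\delta))$ that are closed under $j(h_\delta)$. In $M$ it is a club of $j(\delta)$. Put $E=\bigcup_\delta E_\delta$. For $\eta\in E_\delta$ put $\delta(\eta)=\delta$ and $h(\eta)=j(h_\delta)(\eta)$.

The function $h$ is amenable, and $E$ is disjoint from $j[\kappa]$. For $\eta\in E$, the interval $(\eta,h(\eta)]$ contains no point of $E\cup j[\kappa]$.

Write $U^\gamma_\delta$ for $U_{e^\gamma_\delta}$. Say that a property holds for *almost all $\eta$* if

> for all sufficiently large $\gamma\in D$, for $\mathcal U$-most $\delta$, the property holds on some member of $U^\gamma_\delta$.

This defines a proper filter that contains $E$. It has the following *diagonal property*: if each $B_\xi$ ($\xi<\kappa$) contains almost all $\eta$, then almost all $\eta$ lie in $\bigcap_{\xi<\delta(\eta)}B_\xi$. This follows from the regularity of $\mu$, the normality of $\mathcal U$, and the completeness of the measures $U^\gamma_\delta$. In particular, the filter is $\kappa$-complete.

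Let $F:(\kappa')^{<\omega}\to\lambda$ be amenable. Choose $\gamma_0<\gamma_1$ in $D$ such that all the sets $F|j(\delta)$ lie in $\{x_\alpha:\alpha<\gamma_0\}$. By (U2) and the definition of $s_e$, for every $\gamma\ge\gamma_1$ in $D$ and $\mathcal U$-most $\delta$,
$$j(\rho_\delta)(F|j(\delta))<s_{e^\gamma_\delta}(j(\bar\gamma_1)).\tag{4.2}$$

**Lemma 4.3.** *Let $0<\nu<\lambda$, and let $F:(\kappa')^{<\omega}\to\nu$ be amenable. There is an amenable $LF:(\kappa')^{<\omega}\to\nu$ such that, for all large $\gamma\in D$ and $\mathcal U$-most $\delta$,*
$$\lim\nolimits_{U^\gamma_\delta}F(a,\cdot)=LF(\delta,a)\qquad\text{for all }a\in j(\delta)^{<\omega}.$$

*Proof.* Define $LF$ by this equation with $\gamma=\gamma_1$, giving it value $0$ where the left side is undefined. For $\xi<\kappa$, the function $LF|j(\xi)$ is determined by its $\kappa$ many sections $LF(\delta,\cdot)|j(\xi)$. All of them lie in $j(V_{\xi+\omega+1})$. So $LF$ is amenable by (J3).

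For $\gamma\ge\gamma_1$ and $\mathcal U$-most $\delta$, the schedule of $e^{\gamma_1}_\delta$ is an initial segment of the schedule of $e^\gamma_\delta$. Apply (4.2) and (L1). ∎

### 4.5. Tame functions

Let $G'$ be an amenable function on $[\kappa',\mu')\times\kappa'$ with $G'(\alpha,\xi)\in V^M_\alpha$. Call $G'$ *tame* if, for every $x\in j(V_\mu)$ and every amenable $F:(\kappa')^{<\omega}\to\lambda$, there are $\gamma<\gamma'$ in $D$ such that the following holds for almost all $\eta$:

> There is $N\subseteq j(X^{\gamma'}_{\delta(\eta)})$, containing $x$ and $j(\gamma)$, such that in $M$ the pair $P=(N,G'\restriction N)$ is a patch of height $h(\eta)$ and $P\restriction j(\gamma)$ captures $F|h(\eta)$.

**Lemma 4.4.** *$G^*$ is tame.*

*Proof.* Given $x$ and $F$, choose $\gamma_0<\gamma_1$ as in (4.2), with $x\in j(V_{\gamma_0})$. Choose $\gamma_1<\gamma_2<\gamma_3$ in $D$. We show that $\gamma=\gamma_2$ and $\gamma'=\gamma_3$ work. Let $\gamma_4>\gamma_3$ be any member of $D$, and write
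$$e=e^{\gamma_4}_\delta,\qquad O=\bigcup_{\xi<\delta}j(X^{\gamma_4}_\xi).$$

For $\mathcal U$-most $\delta$ the chart $e$ exists, and $x,j(\gamma_3)\in j(\operatorname{ran}e)$. In $M$, the set $O$ is a subset of $j(\operatorname{ran}e)$ of size $<j(\delta)$. Hence $O\in j(\operatorname{ran}e)$.

First, $G^*$ agrees with $G_e$ on $\operatorname{dom}G_e\setminus O$. Indeed, a point of disagreement lies either in $\operatorname{ran}j$, or in $\operatorname{dom}G_{e'}$ for a $\delta'$-chart $e'$ with $\delta'<\delta$. In both cases it lies in $j(y)$ for some $y\subseteq\operatorname{ran}e$ of size $<\delta$, and so in $O$.

Second, $G^*[O]\subseteq O$ for club many $\delta$. Indeed, by amenability, for each $\xi<\kappa$ there is $\xi'<\kappa$ with $G^*[j(X^{\gamma_4}_\xi)]\subseteq j(X^{\gamma_4}_{\xi'})$.

Fix $\delta$ with these properties that also satisfies (4.2), and (U2) for $\gamma_0,\dots,\gamma_4$. In $M$, apply (L2) to the schedule $s_e$, the ordinals $j(\bar\gamma_1)<j(\bar\gamma_2)$, the coloring $F|j(\delta)$, and the $j(e)$-preimage of $\langle x,O,j(\gamma_3)\rangle$. Then apply $j(e)$, which fixes every set of rank $<j(\delta)$. For $U_e$-most $\eta$ we obtain $N'\subseteq j(\operatorname{ran}e)$ such that:

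* $x,O,j(\gamma_2),j(\gamma_3)\in N'$;
* $(N',G_e\restriction N')$ is a patch of height $h(\eta)$;
* its restriction to $j(\gamma_2)$ captures $F|h(\eta)$.

Since $O\in N'$ is small, $O\subseteq N'$ and $|O|^M<h(\eta)$. By the two observations above and Lemma 2.3, we may replace $G_e$ by $G^*$ in these statements. The set $N=N'\cap j(V_{\gamma_3})$ is as required. ∎

**Lemma 4.5.** *Every tame $G'$ is $j(\mathbb H)$-generic over $M$. Moreover, for each amenable $F:(\kappa')^{<\omega}\to\nu$, where $0<\nu<\lambda$, there are a function $B_F:(\kappa')^{<\omega}\to\nu$ in $M[G']$ and an amenable function $\iota_F$ on $E$, with $\iota_F(\eta)<h(\eta)$, such that for almost all $\eta$,*
$$F(a)=B_F(\iota_F(\eta),a)\qquad\text{for all }a\in h(\eta)^{<\omega}.\tag{4.3}$$

*Proof.* Every maximal antichain in $M$ belongs to $j(V_\mu)$. Taking it as $x$ shows that $G'$ extends one of its members. So $G'$ is generic.

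Given $F$, take $\gamma$ from the definition of tameness. Let $B_F(\iota,a)=\dot f^{G'}(a)$ if $\dot f=G'(j(\gamma),\iota)$ is a name and this value is an ordinal below $\nu$. Let $B_F$ be $0$ otherwise.

By (2.1), for almost all $\eta$ the capturing name is $G'(j(\gamma),\iota)$ for some $\iota<h(\eta)$. Let $\iota_F(\eta)$ be the least ordinal below $h(\eta)$ that satisfies (4.3), or $0$ if there is none. Since $j(\mathbb H)$ is $\kappa'$-closed in $M$, every coloring in $M[G']$ is amenable. Thus $F$, $B_F$ and $h$ are amenable, and so is $\iota_F$. ∎

## 5. Extending sets with few colors

For $\alpha\in[\kappa,\mu)$, call an amenable function $u:\kappa'\to j(V_\alpha)$ *faithful at $\alpha$* if $u(0)=G^*(j(\alpha),0)$ and the following holds for almost all $\eta$:

> If $\xi<h(\eta)$ and $u(\xi)\ne G^*(j(\alpha),\xi)$, then $\xi\le\eta$ and $u(\xi)\in V^M_{h(\eta)}$.

**Lemma 5.1.** *Suppose $G'$ is obtained from $G^*$ by replacing each column $j(\alpha)$ by a function that is faithful at $\alpha$. Then $G'$ is tame.*

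*Proof.* A small set meets fewer than $\kappa$ columns of the form $j(\alpha)$, so $G'$ is amenable.

Given $x$ and $F$, take $\gamma<\gamma'$ from the tameness of $G^*$. By the diagonal property, almost all $\eta$ satisfy the displayed condition for every column $j(\alpha)$ with $\alpha\in X^{\gamma'}_{\delta(\eta)}$. Take such an $\eta$, together with a witness $N$ for $G^*$. Then $G'\restriction N$ and $G^*\restriction N$ differ only on $j[X^{\gamma'}_{\delta(\eta)}]\times(\eta+1)$. This set has size $<h(\eta)$ in $M$, and the new values lie in $V^M_{h(\eta)}\subseteq N$. Apply Lemma 2.3 to the patch and to its restriction to $j(\gamma)$. ∎

For a family $\mathcal F$ of colorings, write $\mathcal F[S]=\bigcup_{F\in\mathcal F}F[S^{<\omega}]$.

**Theorem 5.2.** *For every $p:\mu\to j(V_\mu)$ there is $G'\in V[G]$, $j(\mathbb H)$-generic over $M$, with the following properties.*

**(a)** *Some function $p'\in M[G']$ satisfies $p'(j(\beta))=p(\beta)$ for all $\beta<\mu$.*

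**(b)** *Let $\mathcal U'$ be a normal measure on $\kappa'$ in $M[G']$ that satisfies (U1) for $G'$, and let $0<\nu<\lambda$. Let $\mathcal C$ be the set of functions $\kappa^{<\omega}\to\nu$ in $V[G]$, and $\mathcal C'$ the set of functions $(\kappa')^{<\omega}\to\nu$ in $M[G']$. Then the following holds for club many countable $Y\subseteq\nu\cup\mathcal C\cup\mathcal C'$:*

> *If $A\in\mathcal U$ and $(Y\cap\mathcal C)[A]\subseteq Y$, then there is $A'\in\mathcal U'$ with $j[A]\subseteq A'$ and $(Y\cap\mathcal C')[A']\subseteq Y$.*

*Proof.* **Construction of $G'$.** A *task* is a triple $(A,\tau,\mathcal G)$, where $A\subseteq\kappa$, $\tau\subseteq\lambda$ is countable, and $\mathcal G$ is a countable set of amenable functions $(\kappa')^{<\omega}\to\lambda$. Relative to a task, call $S\subseteq\kappa'$ *good* if $\mathcal G[S]\subseteq\tau$.

A function $u$ on $\kappa'$ is *decoded* as follows. Start with $S_1=A$, and take unions at limits. For $\xi\ge1$, put $S_{\xi+1}=S_\xi\cup u(\xi)$ if $u(\xi)$ is a bounded subset of $\kappa'$ and this union is good. Otherwise put $S_{\xi+1}=S_\xi$. We say that $u$ *solves* the task if $j[A]\subseteq S_{\kappa'}$.

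By (J4) and $\mu^\kappa=\mu$, there are $\mu$ tasks. Enumerate them with indices $\alpha\in[\kappa,\mu)$. If some function faithful at $\alpha$ solves the $\alpha$-th task, replace column $j(\alpha)$ of $G^*$ by one such function. Otherwise leave that column unchanged. Call the result $G'$.

By Lemmas 5.1 and 4.5, $G'$ is tame and generic. By (4.1), $p'(\beta)=G'(j(w)(\beta),0)$ witnesses (a).

**Safe sets.** To prove (b), fix $\mathcal U'$, $\nu$, and maps $F\mapsto LF,B_F,\iota_F$ as in Lemmas 4.3 and 4.5. For large $\chi$, let $Y\prec H(\chi)$ be countable and contain these objects, $\mathcal C'$, and $j\restriction V_{\mu+1}$. The traces of such $Y$ on $\nu\cup\mathcal C\cup\mathcal C'$ include a club, so it suffices to treat this $Y$.

Let $\mathcal F$ be the set of amenable functions $(\kappa')^{<\omega}\to\nu$ in $Y$. Put $\tau=Y\cap\nu$ and $\mathcal G=Y\cap\mathcal C'\subseteq\mathcal F$. Both families are closed under permuting and identifying variables. Let $A$ be as in (b), and let $\alpha$ be the index of the task $(A,\tau,\mathcal G)$. We show that this task has a solution that is faithful at $\alpha$.

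Call $S$ *safe* if $\mathcal F[S]\subseteq\tau$. Safe sets are good. The set $A$ is safe, since $F|\kappa\in Y\cap\mathcal C$ for $F\in\mathcal F$. For $\eta\in E$ put
$$\Pi(\eta)=\{\iota_F(\eta):F\in\mathcal F\}.$$
We need three facts.

**(S1)** *If $S\supseteq A$ is safe and $\xi\in A$, then $S\cup\{j(\xi)\}$ is safe.*

For $F\in\mathcal F$, consider the function $(a,\xi)\mapsto F(a,j(\xi))$ for $\xi<\kappa$, extended by $0$ elsewhere. It is amenable by (J3), as in Lemma 4.3. So it belongs to $\mathcal F$, and (S1) follows.

**(S2)** *If $\eta\in E$ and $S\cup\{\eta\}$ is safe, then $S\cup\Pi(\eta)$ is safe.*

This holds because, for $F,F_1,\dots,F_k\in\mathcal F$, the function $(a,\eta)\mapsto F(a,\iota_{F_1}(\eta),\dots,\iota_{F_k}(\eta))$, extended by $0$, belongs to $\mathcal F$.

**(S3)** *For almost all $\eta$, every good $S$ with $\Pi(\eta)\subseteq S\subseteq h(\eta)$ is safe.*

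Almost all $\eta$ satisfy (4.3) for every $F\in\mathcal F$. For such $\eta$ and $a\in S^{<\omega}$, we have $F(a)=B_F(\iota_F(\eta),a)\in\tau$, because $B_F\in\mathcal G$.

**A solution.** For $1\le\xi<\kappa'$ put
$$v(\xi)=\begin{cases}\{\xi\}&\text{if }\xi\in j[A],\\ \Pi(\xi)&\text{if }\xi\in E,\\ G^*(j(\alpha),\xi)&\text{otherwise.}\end{cases}$$
This function is amenable. We define $u$ and its decoding $\langle S_\xi\rangle$ together. Let $u(0)=G^*(j(\alpha),0)$. For $\xi\ge1$, let $u(\xi)=\emptyset$ if $v(\xi)$ is a bounded subset of $\kappa'$ and $S_\xi\cup v(\xi)$ is good but not safe. Otherwise let $u(\xi)=v(\xi)$.

By induction, every $S_\xi$ is safe. By (S1), $u$ solves the task.

Both $u$ and $\langle S_\xi:1\le\xi<\kappa'\rangle$ are amenable. Indeed, the recursion below any $\xi_0<\kappa'$ uses only $v\restriction\xi_0$, $A$, $\tau$, and the restrictions of the countable families $\mathcal F,\mathcal G$ to some $\theta<\kappa'$. All these belong to $M$.

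**The solution is faithful.** We first claim that almost all $\eta$ satisfy:

$(\dagger)$ *$h(\eta)$ is inaccessible in $M$, and for $1\le\xi<h(\eta)$, if $v(\xi)$ is a bounded subset of $\kappa'$, then it is a bounded subset of $h(\eta)$.*

Use the tameness of $G^*$ with $x=j(\alpha)$. For almost all $\eta$, the values $G^*(j(\alpha),\xi)$ with $\xi<h(\eta)$ lie in a patch of height $h(\eta)$. This handles the third case in the definition of $v$. The first case is trivial. In the second, $\xi\le\eta$, and $\Pi(\xi)$ is a countable subset of $h(\xi)\le h(\eta)$.

Next we claim that $S_\eta\cup\{\eta\}$ is safe for almost all $\eta$. Fix a large $\gamma\in D$. For $\mathcal U$-most $\delta$:

* $\delta\in A$;
* the equation of Lemma 4.3 holds for all $F\in\mathcal F$;
* $(\dagger)$ holds for $U^\gamma_\delta$-most $\eta$.

Fix such a $\delta$. By the last item, $S_\xi$ is a bounded subset of $j(\delta)$ for each $\xi<j(\delta)$. The measure $U^\gamma_\delta$ is normal in $M$. So for $U^\gamma_\delta$-most $\eta$ we have $S_\eta\subseteq\eta$ and
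$$F(a,\eta)=LF(\delta,a)\qquad(F\in\mathcal F,\ a\in\eta^{<\omega}).$$
If $a\in S_\eta^{<\omega}$, then the right side lies in $\tau$, because $LF\in\mathcal F$, $\delta\in A\subseteq S_\eta$, and $S_\eta$ is safe. This proves the claim.

By (S2), it follows that $\Pi(\eta)\subseteq S_{\eta+1}$ for almost all $\eta$. Fix such an $\eta$ that also satisfies $(\dagger)$ and (S3), and let $\eta<\xi<h(\eta)$. Then $v(\xi)=G^*(j(\alpha),\xi)$. If this is a bounded subset of $\kappa'$, then
$$\Pi(\eta)\subseteq S_\xi\cup v(\xi)\subseteq h(\eta),$$
so by (S3) the union is safe whenever it is good. Hence in every case $u(\xi)=G^*(j(\alpha),\xi)$.

For $\xi\le\eta$, a changed value is $\emptyset$, $\{\xi\}$ or $\Pi(\xi)$, and each of these lies in $V^M_{h(\eta)}$. So $u$ is faithful at $\alpha$.

**Conclusion.** Since a faithful solution exists, column $j(\alpha)$ of $G'$ solves the task. Let $\langle S'_\xi\rangle$ be the decoding of that column, and put $A'=S'_{\kappa'}$. The task belongs to $M[G']$, by (J3) and closure under countable sequences. So the decoding belongs to $M[G']$. The set $A'$ is good and includes $j[A]$.

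It remains to show that $A'\in\mathcal U'$. For $F\in\mathcal G$, the function $F'(a)=\lim_{\mathcal U'}F(a,\cdot)$ belongs to $\mathcal G$. By normality and (U1), the following hold for $\mathcal U'$-most $\xi$:

* $S'_\xi\subseteq\xi$;
* $G'(j(\alpha),\xi)=\{\xi\}$;
* $F(a,\xi)=F'(a)$ for all $F\in\mathcal G$ and $a\in\xi^{<\omega}$.

For such $\xi$, the set $S'_\xi\cup\{\xi\}$ is good, and so $\xi\in A'$. ∎

## 6. Proof of Theorem A

### 6.1. The iteration

Given a generic $G$ and a function $p:\mu\to{}^\omega\mu$ in $V[G]$, one *step* consists of the following choices in $V[G]$.

1. Choose a normal measure $\mathcal U$ satisfying (U1), and $j:V\to M$ satisfying (J1)–(J4), for which Theorem 5.2 holds.
2. Choose surjections $d:\mu\to\mu'$ and $k:\mu\to\mathcal P(\kappa)^{V[G]}$.
3. Choose $G'$ and $p'$ as in Theorem 5.2 for the function $\beta\mapsto d\circ p(\beta)$. We may require $p':\mu'\to{}^\omega\mu'$.

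By (J2), $j$ is determined by the set $j\restriction V_\kappa$. Fix in $V$ a well-ordering $\lhd$ of a sufficiently large rank initial segment. Make each choice by taking the $\lhd$-least name whose interpretation works. The step is then uniformly definable from $G$, $p$, $\lhd$ and the ground model. By elementarity, the next step can be performed over $M$, from $G'$, $p'$ and $j(\lhd)$.

Start with $M_0=V$, $G_0=G$ and a surjection $p_0:\mu\to{}^\omega\mu$, and iterate. We obtain embeddings $j_n:M_n\to M_{n+1}$, models $W_n=M_n[G_n]$, and objects $\mathcal U_n,d_n,k_n,p_n\in W_n$ with
$$p_{n+1}(j_n(\beta))=d_n\circ p_n(\beta).\tag{6.1}$$
Let $j_{mn}$ be the composite maps, and let $\lambda_n,\kappa_n,\mu_n$ be the images of $\lambda,\kappa,\mu$ under $j_{0n}$. Then $\lambda_n<\kappa_n<\mu_n<\lambda_{n+1}$.

The models $W_n$ decrease, and each is closed under countable sequences in $W_0$. The iteration from stage $n$ on is definable in $W_n$.

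**Lemma 6.1.** *The direct limit $M_\omega$ of the models $M_n$ is well-founded.*

*Proof.* This is Gaifman's argument. Suppose not. In $V$, let $\xi$ be least such that some condition forces that, for some initial function $p$, the direct limit of the ordinals $j_{0n}(\xi)$ is ill-founded.

In such an iteration there are $n$ and $\xi'<j_{0n}(\xi)$ such that the limit is ill-founded below the image of $\xi'$. The tail of the iteration is the iteration defined in $M_n[G_n]$ from $p_n$, and ill-foundedness is absolute. So in $M_n$ some condition forces the corresponding statement about $\xi'$. This contradicts the minimality of $j_{0n}(\xi)$ in $M_n$. ∎

Take $M_\omega$ transitive, with limit maps $j_{n\omega}$ and images $\lambda_\omega,\kappa_\omega,\mu_\omega$. Since $\operatorname{crit}j_n=\lambda_n$, we have $\lambda_\omega=\sup_n\lambda_n$. Since each $j_m$ is continuous at $\kappa_m$, the set $j_{n\omega}[\kappa_n]$ is cofinal in $\kappa_\omega$. Hence
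$$\operatorname{cf}^{W_n}(\kappa_\omega)=\kappa_n.\tag{6.2}$$
For an ordinal $\alpha$, write $\alpha_n=j_{n\omega}^{-1}(\alpha)$. This is defined for all large $n$.

### 6.2. The final model

Put
$$T=\{(\beta,\alpha)\in\mu_\omega\times\kappa_\omega:\ \alpha_n\in k_n\big(p_n(\beta_n)(n)\big)\text{ for all large }n\}.$$
This set can be defined from any tail of the iteration, so it lies in every $W_n$. Let $T'\in M_\omega$ be a set of ordinals coding $V_{\kappa_\omega}^{M_\omega}$. It too lies in every $W_n$. Our model is
$$W=L[T,T'].$$
It satisfies ZFC and is contained in every $W_n$.

**Lemma 6.2.** *Let $\langle a_n:n\ge m\rangle\in W_0$, where $a_n\in\mathcal P(\kappa_n)^{W_n}$. Suppose that either*

1. *$j_n[a_n]\subseteq a_{n+1}$ for all $n\ge m$, or*
2. *each $a_n$ is bounded in $\kappa_n$.*

*Then $\bigcup_{n\ge m} j_{n\omega}[a_n]\in W$. The same holds for binary relations.*

*Proof.* Assume (1). Choose $y\in{}^\omega\mu$ with $k_n(d_{n-1}\circ\cdots\circ d_0(y(n)))=a_n$ for all $n\ge m$. Choose $\beta$ with $p_0(\beta)=y$. By (6.1), the section of $T$ at $j_{0\omega}(\beta)$ is
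$$\{\alpha:\alpha_n\in a_n\text{ for all large }n\},$$
which is the desired union.

Under (2), put $a'_m=a_m$ and $a'_{n+1}=a_{n+1}\cup j_n[a'_n]$. Since $M_{n+1}$ is closed under sequences of length $<\kappa_n$ in $W_n$, each $a'_n$ is a bounded subset of $\kappa_n$ in $W_n$. Now apply (1). For relations, use Gödel pairing. ∎

**Lemma 6.3.** *In $W$, $\lambda_\omega$ is a strong limit cardinal of cofinality $\omega$, and $\kappa_\omega=\lambda_\omega^+$.*

*Proof.* Each $\lambda_n$ is inaccessible in $W_n$, and hence in $W$. Lemma 6.2 with $a_{n+1}=\{\lambda_n\}$ gives $\{\lambda_n:n<\omega\}\in W$. This proves the first assertion.

By (6.2), $\operatorname{cf}^W(\kappa_\omega)\ge\kappa_n$ for all $n$. Since $\lambda_\omega$ is singular in $W$, it follows that $\operatorname{cf}^W(\kappa_\omega)>\lambda_\omega$.

Let $\alpha<\kappa_\omega$, and choose $m$ such that $\alpha_m$ is defined. Apply Lemma 6.2(2) to the relations
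$$a_{n+1}=\{(\lambda_n+\xi,\ j_n(\xi)):\xi<\alpha_n\}\in M_{n+1}\qquad(n\ge m).$$
Their first coordinates are not moved by $j_{n+1,\omega}$. So $W$ contains
$$\{(\lambda_n+\xi,\ j_{n\omega}(\xi)):n\ge m,\ \xi<\alpha_n\},$$
a function from a subset of $\lambda_\omega$ onto $\alpha$. Hence $\kappa_\omega=(\lambda_\omega^+)^W$. ∎

### 6.3. The partition relation

Let $c:[\kappa_\omega]^{<\omega}\to\nu$ belong to $W$, where $\nu<\lambda_\omega$. Fix $m$ with $\nu<\lambda_m$. For $n\ge m$, let $\mathcal C_n$ be the set of functions $\kappa_n^{<\omega}\to\nu$ in $W_n$. Since $c\in W_n$, the function
$$c_n(a)=c(j_{n\omega}[\operatorname{ran}a])$$
belongs to $\mathcal C_n$. By Rowbottom's theorem for normal measures, for each $F\in\mathcal C_m$ there is $A_F\in\mathcal U_m$ such that $F[A_F^{<\omega}]$ is countable.

For each $n\ge m$, Theorem 5.2(b), applied in $W_n$ with $\mathcal U'=\mathcal U_{n+1}$, gives a club of countable subsets of $\nu\cup\mathcal C_n\cup\mathcal C_{n+1}$. It is also a club in $W_0$, since $W_n$ is closed under countable sequences. In $W_0$, choose a countable set $Y$ such that:

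* for each $n\ge m$, the trace of $Y$ on $\nu\cup\mathcal C_n\cup\mathcal C_{n+1}$ lies in that club;
* $c_n\in Y$ for all $n\ge m$;
* $F[A_F^{<\omega}]\subseteq Y$ for all $F\in Y\cap\mathcal C_m$.

Let $A_m=\bigcap\{A_F:F\in Y\cap\mathcal C_m\}\in\mathcal U_m$. By Theorem 5.2(b), we can recursively choose $A_n\in\mathcal U_n$ such that, for all $n\ge m$,
$$j_n[A_n]\subseteq A_{n+1},\qquad (Y\cap\mathcal C_n)[A_n]\subseteq Y.$$

By Lemma 6.2, the set $A=\bigcup_{n\ge m}j_{n\omega}[A_n]$ belongs to $W$. It is unbounded in $\kappa_\omega$, so it has size $\kappa_\omega$ in $W$. Each finite subset of $A$ lies in a single $j_{n\omega}[A_n]$. Its color is therefore a value of $c_n$ on $A_n$, and so belongs to $Y\cap\nu$.

Finally, $Y\cap\nu$ is countable in $W$. Indeed, an enumeration of it is a bounded relation on $\lambda_m$ that belongs to $W_m$, and so it belongs to $W$ by Lemma 6.2(2). This proves Theorem A(1) for the cardinal $\lambda_\omega$ of $W$.

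### 6.4. Weak square

Let $\alpha<\kappa_\omega$ be a limit ordinal. If $\operatorname{cf}^{M_\omega}(\alpha)<\lambda_\omega$, let $\mathcal K_\alpha$ be the set of all clubs of $\alpha$ in $M_\omega$ of order type $<\lambda_\omega$. Since $\kappa_\omega$ is inaccessible in $M_\omega$ and $V^{M_\omega}_{\kappa_\omega}\in W$, we have $1\le|\mathcal K_\alpha|^W\le\lambda_\omega$.

Otherwise, for all large $n$ we have $\operatorname{cf}^{M_{n+1}}(\alpha_{n+1})\ge\lambda_{n+1}>\alpha_n$, and so $\sup j_n[\alpha_n]<\alpha_{n+1}$. The images of these suprema under the maps $j_{n+1,\omega}$ form a cofinal subset of $\alpha$ of order type $\omega$. By Lemma 6.2(2), this set lies in $W$. For such $\alpha$, let $\mathcal K_\alpha$ consist of a single cofinal set of order type $\omega$, chosen in $W$.

If $C\in\mathcal K_\alpha$ and $\beta<\alpha$ is a limit point of $C$, then $C\cap\beta\in\mathcal K_\beta$. Thus $\langle\mathcal K_\alpha\rangle$ witnesses $\square^*_{\lambda_\omega}$ in $W$. This completes the proof of Theorem A. ∎
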